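# Instability of all Taylor–Green vortices and of two-wave equilibria for the 2D Euler equations on flat tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dullin, Marangell and Worthington proved that the steady Euler flow with vorticity $\cos(p\cdot x)$ on the square torus is unstable for all but finitely many $p$. We extend this to all steady superpositions of two plane waves of equal wavelength, with arbitrary amplitudes, phases and angle, on every flat torus. The growth rate has a universal lower bound. We also prove that every Taylor–Green vortex on every rectangular torus is unstable. The instabilities are both spectral and nonlinear. No proof uses a computer.

## 1. Introduction

Let $\mathbb T$ be a flat two-torus and $\mathcal L\subset\mathbb R^2$ its lattice of wave vectors. Let $\ell$ be the least number such that $\mathcal L$ contains two independent vectors of length at most $\ell$. For the square torus, $\mathcal L=\mathbb Z^2$ and $\ell=1$. Inner products are averages.

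The Euler equations for a vorticity of mean zero are
$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\Delta^{-1}\omega .$$
Every real solution of $-\Delta\bar\omega=\Lambda\bar\omega$, $\Lambda>0$, is steady. If $\bar u$ is its velocity, the linearised operator on mean-zero $L^2$ functions is
$$L=JH,\qquad J=-\bar u\cdot\nabla,\qquad H=1-G,\qquad G=\Lambda(-\Delta)^{-1}.\tag{1}$$
An eigenvalue of $L$ is *unstable* if its real part is positive.

### Previous results

*One wave.* The main theorem of Dullin, Marangell and Worthington [1] says that $\cos(p\cdot x+a)$ is unstable on the square torus when $|p|^2\notin\{1,2,5\}$. It uses the decomposition of Li [2]; see also [3]. Dullin and Marangell [4] later counted the unstable eigenvalues exactly for primitive $p$, which settles $|p|^2=2,5$.

*Two waves.* These flows have vortices and hyperbolic points, and the spectral problem does not reduce to an ordinary differential equation. Friedlander, Vishik and Yudovich [5] proved instability of certain cat's-eye flows by averaging around rapidly oscillating shears. For the Taylor–Green vortex $\sin x\sin y$, Zhao, Protas and Shvydkoy [6] found an unstable eigenvalue numerically. In 2026, Cao-Labora, Colombo, Dolce and Ventura [7] gave a computer-assisted proof and determined the unstable spectrum, which is not real. Their criterion also detects instabilities of some rescaled vortices $\sin mx\sin ny$.

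I know of no earlier theorem covering all $(m,n)$, all aspect ratios, or arbitrary amplitudes and angles.

### New results

**Theorem A.** On every rectangular torus, every Taylor–Green vortex $\bar\omega=\sin\alpha x\,\sin\beta y$ with $\alpha,\beta>0$ has an unstable eigenvalue.

**Theorem B.** There are absolute constants $C,c>0$ with the following property. Let $\mathbb T$ be any flat torus, let $p,q\in\mathcal L$ satisfy $|p|=|q|\ge C\ell$, and let
$$\bar\omega=A\cos(p\cdot x+a)+B\cos(q\cdot x+b)\not\equiv0 .$$
Then $L$ has an eigenvalue with $\operatorname{Re}\lambda\ge c\|\bar\omega\|_\infty$.

An unstable eigenvalue also exists, without the lower bound on $|p|=|q|$, in each of these cases:

1. $\frac9{10}|p|^2\le|p\cdot q|<|p|^2$;
2. $p\perp q$, $p\neq 0$, and $p/N,q/N\in\mathcal L$ for some integer $N\ge2$.

The threshold and the growth rate are both optimal up to constants. A single wave with $|p|<\ell$ has no unstable eigenvalue, because $H$ is positive on all modes not parallel to $p$. The energy estimate gives $\operatorname{Re}\lambda\le\|\nabla\bar u\|_\infty\le\|\bar\omega\|_\infty$ for the flows of Theorem B.

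**Corollary.** Suppose that the Gram matrix of $\mathcal L$ is not a multiple of a rational matrix. This excludes only countably many shapes of torus. Then every real Laplace eigenfunction with eigenvalue $\Lambda\ge C^2\ell^2$ has an unstable eigenvalue.

Lin [8] showed that spectral instability of a plane flow implies nonlinear instability in the velocity norm. We give a short proof of a version in which the perturbation is smooth and the solution leaves a neighbourhood of the whole eigenspace. Let $\Pi_<$ be the projection onto the modes with $|k|^2<\Lambda$.

**Theorem C.** Suppose that the operator (1) has an unstable eigenvalue. Then there are a real trigonometric polynomial $f$ of mean zero and constants $\delta,C_1>0$ such that, for all small $\varepsilon>0$, the Euler solution with initial vorticity $\bar\omega+\varepsilon f$ satisfies
$$\|\Pi_<\omega(t)\|_{L^2}\ge\delta\quad\text{for some }0\le t\le C_1\log(1/\varepsilon).$$

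The constants in Theorem B come from compactness and are not explicit. On a given torus, the theorem leaves finitely many eigenspaces only partly decided. Superpositions of three or more waves are not treated.

## 2. Three lemmas

In this section $J$ is skew-adjoint on a complex Hilbert space $\mathcal H$. The operator $G$ is positive, injective and Hilbert–Schmidt, and $JG^{1/2}$ is everywhere defined and bounded. We put $H=1-G$, $H[w]=\langle Hw,w\rangle$, and $L=JH$ with domain $D(J)$. Thus $\ker H$ is a finite-dimensional subspace of $D(J)$.

Let $P$ be the orthogonal projection onto $\ker J$, and let $\mathcal R=\overline{\operatorname{ran}J}=\ker P$. Following Lin [9], define
$$\mathfrak a(f)=\|G^{-1/2}f\|^2-\|f\|^2+\|Pf\|^2 .$$
Then
$$\mathfrak a(f)<0\quad\Longrightarrow\quad H[(1-P)f]<0.\tag{2}$$
Indeed, with $w=(1-P)f$ the hypothesis reads $\|G^{-1/2}f\|<\|w\|$. Hence $\|w\|^2=\langle w,f\rangle<\|G^{1/2}w\|\,\|w\|$.

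The lemmas below are versions of known tools. The first rests on Pontryagin's theorem [10], whose use for Hamiltonian PDEs is developed by Lin and Zeng [11]. The theorem says that a self-adjoint operator in a Pontryagin space of negative index $n$ has, in its domain, an $n$-dimensional nonpositive invariant subspace on which its spectrum lies in the closed upper half-plane.

**Lemma 1.** Suppose that $H$ has a negative eigenvalue and $L$ has no unstable eigenvalue. Then there are $\mu\in\mathbb R$ and $w\in D(J)$, with $Hw\ne0$ and $H[w]\le0$, such that either $\mu\ne0$ and $Lw=i\mu w$, or $\mu=0$ and $Lw\in\ker H$.

*Proof.* Let $J'$ be the compression of $J$ to $(\ker H)^\perp$. It is skew-adjoint, because $J-(J'\oplus0)$ is bounded and skew-symmetric. So $iJ'H$ is self-adjoint in the Pontryagin space $(\ker H)^\perp$ with form $H[\cdot]$.

Pontryagin's theorem gives $w'\ne0$ in this space with $H[w']\le0$ and $J'Hw'=\lambda w'$, where $\operatorname{Re}\lambda\ge0$. If $\lambda=0$, take $w=w'$. Otherwise $w=Lw'/\lambda$ differs from $w'$ by an element of $\ker H$ and satisfies $Lw=\lambda w$. So $\lambda$ is imaginary. ∎

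A *splitting* is an orthogonal decomposition $\mathcal H=\mathcal E\oplus\mathcal O$ whose involution $1\oplus(-1)$ commutes with $G$ and anticommutes with $J$. When a splitting exists, $L$ is similar to $-L$, so the sign of $J$ is immaterial. The next lemma is of Grillakis–Jones type [12].

**Lemma 2.** Given a splitting, let $N$ be the number of negative eigenvalues of $H|_{\mathcal O}$. On $\mathcal D=D(J)\cap\mathcal O\cap(\ker H)^\perp$ define
$$Q_\lambda(g)=\lambda^2\langle H^{-1}g,g\rangle+H[Jg].$$

(a) If $\lambda_0>0$ and $Q_{\lambda_0}$ is negative definite on a subspace of dimension $N+1$, then $L$ has a real eigenvalue $\lambda\ge\lambda_0$.

(b) If $H|_{\mathcal O}$ is injective and $\mathfrak a$ is negative definite on a subspace of $\mathcal E$ of dimension $N+1$, then $L$ has a positive eigenvalue.

*Proof.* (a) Give $\mathcal D$ the graph norm. Then $Q_\lambda$ is a compact perturbation of $\lambda^2\|g\|^2+\|Jg\|^2$ and depends continuously on $\lambda>0$. Its negative index is therefore constant on any interval on which it is nondegenerate.

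On the positive spectral subspace of $H|_{\mathcal O}$ we have $H^{-1}\ge1$. Also $H[Jg]\ge-\|JG^{1/2}\|^2\|g\|^2$. So the index is at most $N$ for large $\lambda$. Hence there are $\lambda\ge\lambda_0$ and $0\neq g\in\mathcal D$ with
$$\lambda^2\langle H^{-1}g,\chi\rangle+\langle HJg,J\chi\rangle=0\qquad(\chi\in\mathcal D).$$
The second term vanishes for $\chi\in\mathcal E\cap D(J)$, and $\ker H$ is finite-dimensional. So that term is a bounded functional of $\chi\in D(J)$ in the norm of $\mathcal H$, and $HJg\in D(J)$.

The vector $w=\lambda^{-2}JHJg\in\mathcal O$ satisfies $Hw=g$, and hence $L^2w=\lambda^2w$. Since $Lw\in\mathcal E$, the vector $\lambda w+Lw$ is nonzero. It is an eigenvector with eigenvalue $\lambda$.

(b) By (2), $H$ is negative definite on an $(N+1)$-dimensional subspace of $\mathcal E\cap\mathcal R=\overline{J\mathcal D}$. By approximation, the same holds for a subspace of $J\mathcal D$. Apply (a) with $\lambda_0$ small. ∎

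Part (b) of the next lemma is Lin's parity criterion [9]. For related determinants see [7, 13].

**Lemma 3.** (a) Suppose that $G_n\to G$ in Hilbert–Schmidt norm and $J_n\to J$ pointwise on a common core. Then every unstable eigenvalue of $L$ is a limit of eigenvalues of $L_n$.

(b) Suppose that $J$ and $G$ commute with a complex conjugation. Suppose also that $H[\cdot]$ takes a negative value on $\mathcal R$, but is not nonpositive on any two-dimensional subspace of $\mathcal R$. Then $L$ has a positive eigenvalue.

*Proof.* For $\operatorname{Re}\lambda>0$ let $K(\lambda)=J(J-\lambda)^{-1}G$, so that $L-\lambda=(J-\lambda)(1-K(\lambda))$. The unstable eigenvalues are the zeros of the holomorphic function $d(\lambda)=\det_2(1-K(\lambda))$.

Recall that $\det_2$ is continuous in Hilbert–Schmidt norm, and that $B_nG\to BG$ in that norm whenever $B_n\to B$ strongly [14]. In particular $d(\lambda)\to1$ as $\lambda\to+\infty$.

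In (a) the resolvents of $J_n$ converge strongly. So $d_n\to d$ locally uniformly, and Hurwitz's theorem applies.

In (b), $d$ is real on $(0,\infty)$, and $K(\lambda)\to(1-P)G$ as $\lambda\downarrow0$. Thus $d(0+)=\prod(1-\nu_j)e^{\nu_j}$, where $\nu_1\ge\nu_2\ge\dots$ are the eigenvalues of the compression of $G$ to $\mathcal R$. The hypotheses say that $\nu_1>1>\nu_2$. Hence $d(0+)<0$, and $d$ has a positive zero. ∎

## 3. Proof of Theorem A

We may assume $\alpha\le\beta$. Put
$$X=\alpha x,\quad Y=\beta y,\quad \sigma=\frac{\alpha^2}{\alpha^2+\beta^2},\quad \tau=1-\sigma,\quad \varrho=\frac\tau\sigma\ge1.$$
Up to a nonzero real factor,
$$J=\cos X\sin Y\,\partial_Y-\sin X\cos Y\,\partial_X .$$
Let $\mathcal S$ be the closed span of $\cos jX\cos lY$ with $j,l\ge0$ and $j+l$ odd. On this function $G^{-1}$ acts as $\kappa=\sigma j^2+\tau l^2$.

The flow of $J$ commutes with $X\mapsto-X$, with $Y\mapsto-Y$, and with translation by $(\pi,\pi)$. So it preserves $\mathcal S$. A splitting of $\mathcal S$ is given by $\mathcal E=\{l\text{ even}\}$ and $\mathcal O=\{l\text{ odd}\}$. We prove that $L|_{\mathcal S}$ has an unstable eigenvalue.

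Suppose first that $\varrho>8$, that is, $9\sigma<1$. On $\mathcal O$, the operator $H$ is injective and its only negative mode is $\cos Y$. The functions $\cos X$ and $\cos3X$ are odd about the centre of each cell, while the streamlines are symmetric about it. So $P$ annihilates both functions, and $\mathfrak a$ is negative definite on their span. Lemma 2(b) applies.

Now let $1\le\varrho\le8$. The negative modes of $H$ on $\mathcal S$ are $\cos X$ and $\cos Y$, and $\ker H\subset\mathbb C\cos3X$. Assume that there is no unstable eigenvalue, and take $\mu,w$ from Lemma 1. After complex conjugation, $\mu\ge0$. Write
$$z=2\mu,\qquad g=Hw\neq0,\qquad \phi=Gw=\sum\phi_{jl}\cos jX\cos lY .$$
This series converges in the Sobolev space $W^{2,2}$, hence in the Hölder space $C^{1/2}$.

The inequality $H[w]\le0$ will force $\phi$ to be concentrated on its lowest modes. Resonances near a separatrix will impose a linear identity that is incompatible with this concentration.

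### Step 1. The lowest modes

We have
$$J\cos X=\tfrac12(1-\cos2X)\cos Y,\qquad J\cos Y=-\tfrac12\cos X\,(1-\cos2Y).$$
Pairing $Jg-i\mu w\in\ker H$ with $\cos X$ and $\cos Y$ gives
$$2iz\phi_{10}=2\phi_{01}+3\phi_{21},\qquad -2iz\phi_{01}=2\phi_{10}+3\phi_{12}.$$
With $\xi=\phi_{01}$ and $\eta=i\phi_{10}$, this becomes
$$\phi_{21}=\tfrac23(z\eta-\xi),\qquad \phi_{12}=-\tfrac{2i}3(z\xi-\eta).\tag{3}$$

Let $\mathcal I$ be the set of indices $(j,l)$ of $\mathcal S$ with $l\ge1$, other than $(0,1)$, $(2,1)$ and $(1,2)$. Let $\epsilon_0=1$ and $\epsilon_j=2$ for $j\ge1$. Define the nonnegative sums
$$R=\sum_{\mathcal I}\frac{\kappa(\kappa-1)}{\epsilon_j\sigma\tau}|\phi_{jl}|^2,\qquad R'=\sum_{j\ge3}\frac{\kappa(\kappa-1)}{\sigma\tau}|\phi_{j0}|^2 .$$
By (3),
$$\frac{2H[w]}{\sigma\tau}=-|\xi|^2-|\eta|^2+\tfrac23\Big(1+\frac4\varrho\Big)|z\eta-\xi|^2+\tfrac23(1+4\varrho)|z\xi-\eta|^2+R+R'.$$
The two coefficients involving $\varrho$ are at least $1$ and $3$ respectively. Since $H[w]\le0$,
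$$R+R'\le-3z^2|\xi|^2+8z\operatorname{Re}(\xi\bar\eta)-(2+z^2)|\eta|^2\le\frac{z^2(10-3z^2)}{2+z^2}|\xi|^2.\tag{4}$$

Suppose that $z\xi=0$. Then $\eta=R=R'=0$, so $g=-\sigma\xi(1+2\cos2X)\cos Y$. As $g\ne0$, we have $\xi\ne0$ and hence $\mu=0$. But $Jg=3\sigma\xi\sin^2Y$ on the line $X=0$, which contradicts $Jg\in\mathbb C\cos3X$.

Therefore $\xi\ne0$ and $0<z^2\le10/3$. In particular $0<\mu<1$, and
$$Jg=i\mu(g+\phi).\tag{5}$$

### Step 2. An identity on the separatrix

Resonant orbits have been used to exclude embedded eigenvalues in other problems, for example for BGK waves [15]. Here we let them converge to a separatrix and obtain a Melnikov-type integral.

For $0<c<1$ let $Z_c(t)$ be the trajectory of $J$ starting at $(\arcsin c,\pi/2)$. It traverses the curve $\sin X\sin Y=c$ in $(0,\pi)^2$. Its period $T(c)$ is smooth and tends to infinity as $c\to0$. The coordinates $(c,t)$ preserve area.

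By (5), for almost every $(c,t)$,
$$(e^{-i\mu T(c)}-1)\,e^{-i\mu t}g(Z_c(t))=i\mu\int_t^{t+T(c)}e^{-i\mu t'}\phi(Z_c(t'))\,dt'.\tag{6}$$
The right side is continuous. At a level $c_*$ with $\mu T(c_*)\in2\pi\mathbb Z$, it is independent of $t$. It must vanish there: otherwise $|g|\ge\mathrm{const}/|c-c_*|$ nearby, contradicting $g\in L^2$.

Choose $c_n\to0$ with $\mu T(c_n)=2\pi n$ for all large $n$, and write $T=T(c_n)$. The rotation $\Theta(X,Y)=(Y,\pi-X)$ advances each trajectory by a quarter period. Put
$$\Phi_n=\sum_{j=0}^3i^{-nj}\,\phi\circ\Theta^j,$$
which depends only on $n$ modulo $4$. The vanishing of the right side of (6) says that
$$\int_{-T/8}^{T/8}e^{-i\mu t}\Phi_n(Z_{c_n}(t))\,dt=0.$$

For a function $f$, write $f^-=f(0,0)$ and $f^+=f(0,\pi)$. Since $\Phi_n^+=i^n\Phi_n^-$ and $\mu T/8=\pi n/4$, direct integration gives
$$i\mu\int_{-T/8}^{T/8}e^{-i\mu t}\Phi_n^{\operatorname{sgn}t}\,dt=\Phi_n^+-\Phi_n^-.$$
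Hence
$$\Phi_n^+-\Phi_n^-+i\mu\int_{-T/8}^{T/8}e^{-i\mu t}\big(\Phi_n(Z_{c_n}(t))-\Phi_n^{\operatorname{sgn}t}\big)\,dt=0.\tag{7}$$

For $-T/8\le t\le0$ the trajectory satisfies $0<X\le Y\le\pi/2$, so $\sin^2X\le c_n$. For large $n$ this gives $\dot Y\ge\frac12\sin Y$, and therefore $X\le Y\le2e^{t/2}$. By symmetry, $X\le\pi-Y\le2e^{-t/2}$ for $0\le t\le T/8$. So the integrand in (7) is $O(e^{-|t|/4})$, uniformly in $n$.

As $c\to0$, we have $Z_c(t)\to Z_0(t)=(0,Y(t))$, where $\cos Y(t)=-\tanh t$. Define a continuous linear functional on $C^{1/2}$ by
$$\mathcal M(f)=f^+-f^-+i\mu\int_{\mathbb R}e^{-i\mu t}\big(f(Z_0(t))-f^{\operatorname{sgn}t}\big)\,dt .$$
Let $n\to\infty$ in (7) along each residue class modulo $4$. Dominated convergence gives $\mathcal M(\Phi_n)=0$ for $n=0,1,2,3$. Adding these four identities gives $\mathcal M(\phi)=0$.

For smooth $f$, integration by parts shows that $\mathcal M(f)=\int e^{-i\mu t}\frac d{dt}f(Z_0(t))\,dt$. In particular
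$$\mathcal M(\cos Y)=-\frac{\pi\mu}{\sinh(\pi\mu/2)}\ne0.$$
Put $m_l=\mathcal M(\cos lY)/\mathcal M(\cos Y)$. Along $Z_0$ we have $\frac d{dt}\cos lY=\frac l2\big(\cos(l+1)Y-\cos(l-1)Y\big)$. One more integration by parts gives
$$m_0=0,\qquad m_1=1,\qquad m_{l+1}=m_{l-1}+\frac{2i\mu}l\,m_l.\tag{8}$$

Thus $\mathcal M(\phi)=0$ reads $\sum m_l\phi_{jl}=0$. By (3), $\phi_{01}+\phi_{21}+iz\phi_{12}=\frac13(1+2z^2)\xi$. Therefore
$$\tfrac13(1+2z^2)\,\xi=-\sum_{\mathcal I}m_l\phi_{jl}.\tag{9}$$

### Step 3. Two estimates

We first show that
$$|m_l|^2\le\frac{2(2+z^2)}{4-z}\qquad(l\ge1).\tag{10}$$
For $0\le\theta<1$ let
$$q_\theta(a,b)=\frac{|a|^2+|b|^2-2\theta\operatorname{Im}(\bar ab)}{1-\theta}=|a|^2+|b|^2+\frac\theta{1-\theta}|a+ib|^2 .$$
This is nondecreasing in $\theta$. Expansion shows that $q_\theta(b,a+2i\theta b)=q_\theta(a,b)$. By (8), the sequence $q_{\mu/l}(m_{l-1},m_l)$ is therefore nonincreasing. Its value at $l=2$ is $(1+2\mu^2)/(1-\mu/2)$, which proves (10).

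Next we show that
$$S:=\sum_{\mathcal I}\frac{\epsilon_j\sigma\tau}{\kappa(\kappa-1)}=\sum_{\mathcal I}\frac{\epsilon_j\,\varrho}{(j^2+\varrho l^2)\big(j^2-1+\varrho(l^2-1)\big)}\le\frac16.\tag{11}$$

*Terms with $l=1$.* Here $j=4,6,\dots$, and $\sum_{j=6,8,\dots}(j^2-1)^{-1}=\frac1{10}$. These terms sum to at most
$$\frac{2\varrho}{15(16+\varrho)}+\frac{\varrho}{5(36+\varrho)}.$$
This is less than $0.047$ for $\varrho\le4$, and less than $0.081$ for $\varrho\le8$.

*Terms with $l=2$.* Here $j=3,5,\dots$. With $v=j^2-1$, the denominator is at least $(v+4\varrho)(v+3\varrho)\ge13v\varrho$. Since $\sum1/v=\frac14$, these terms sum to at most $\frac1{26}<0.039$.

*Terms with $l\ge3$.* Put $b=l\sqrt\varrho\ge3$. Then $j^2-1+\varrho(l^2-1)\ge(1-2/l^2)(j^2+b^2)$. Poisson summation over either parity class of $j\in\mathbb Z$ gives
$$\sum_j\frac{b^2}{(j^2+b^2)^2}\le\frac\pi{4b}\sum_{n\in\mathbb Z}(1+\pi|n|b)e^{-\pi|n|b}<\frac{0.8}b .$$
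So these terms sum to at most
$$\frac{0.8}{\sqrt\varrho}\sum_{l\ge3}\frac1{l(l^2-2)}\le\frac{0.8}{\sqrt\varrho}\cdot\frac87\sum_{l\ge3}\frac1{l(l^2-1)}=\frac{0.8}{\sqrt\varrho}\cdot\frac2{21}<\frac{0.077}{\sqrt\varrho}.$$

Altogether $S<0.163$ for $1\le\varrho\le4$, and $S<0.159$ for $4\le\varrho\le8$. This proves (11).

### Step 4. The contradiction

Apply Cauchy–Schwarz to (9), and then use (10), (11) and (4):
$$\frac{(1+2z^2)^2}9|\xi|^2\le\frac{2(2+z^2)}{4-z}\,SR\le\frac{z^2(10-3z^2)}{3(4-z)}|\xi|^2 .$$
Since $(1+2z^2)^2\ge8z^2$ and $z\xi\ne0$, it follows that $8(4-z)\le3(10-3z^2)$. Equivalently, $9z^2-8z+2\le0$. This quadratic has no real root, so we have a contradiction. Theorem A is proved. ∎

## 4. Every two-wave flow has an unstable Bloch space

Let $p,q$ be independent, with $|p|=|q|$. After a translation, an exchange of $p$ and $q$, and a change of sign of $q$ if needed, we may write
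$$\bar\omega=A\psi,\qquad \psi=\cos s+r\cos t,\qquad s=p\cdot x,\quad t=q\cdot x,$$
where $A>0$, $0\le r\le1$, and $\gamma=p\cdot q/|p|^2\in[0,1)$. In Sections 4 and 5, $t$ is a space variable.

For $k\in\mathbb R^2$ let $\mathcal H_k$ have the orthonormal basis $e_{m,n}=e^{i(ms+nt)}$, where $(m,n)\in(k+\mathbb Z^2)\setminus\{0\}$. Define
$$J=-\sin s\,\partial_t+r\sin t\,\partial_s,\qquad Ge_{m,n}=\kappa(m,n)^{-1}e_{m,n},\qquad h=1-\kappa^{-1},$$
where
$$\kappa(m,n)=m^2+n^2+2\gamma mn=\tfrac{1+\gamma}2(m+n)^2+\tfrac{1-\gamma}2(m-n)^2.\tag{12}$$
Thus $H$ is the multiplier $h$. If $k_1p+k_2q\in\mathcal L$, then $\mathcal H_k$ is an invariant subspace of $L^2(\mathbb T)$. On it, the operator (1) equals
$$\pm A\sqrt{1-\gamma^2}\,JH.\tag{13}$$

Let $\mathcal E$ and $\mathcal O$ be spanned by the modes for which $(m,n)-k$ has even and odd coordinate sum, respectively. This is a splitting.

**Proposition 4.** For every $\gamma\in[0,1)$ and $r\in[0,1]$, there is $k\notin\mathbb Z^2$ such that $JH$ has an unstable eigenvalue on $\mathcal H_k$.

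The proof has six cases.

| Case | $\gamma$ | $r$ | $k$ |
|---|---|---|---|
| 1 | $(\frac12,1)$ | $1$ | $(\frac12,\frac12)$ |
| 2 | $(\frac12,1)$ | $[0,1)$ | $\varepsilon(-\gamma,1)$, $\varepsilon>0$ small |
| 3 | $[\frac14,\frac12]$ | $[0,\frac14]$ | $(\frac{13}{20},-\frac7{20})$ |
| 4 | $[0,\frac14)$ | $[0,1]$ | $(0,\frac12)$ |
| 5 | $[\frac14,\frac25]$ | $[\frac14,1]$ | $(0,\frac12)$ |
| 6 | $[\frac25,\frac12]$ | $[\frac14,1]$ | $(\frac12,0)$ |

### A bound for $P$

Modulo $2\pi\mathbb Z^2$, the set $\{|\psi|>1-r\}$ consists of the vortex
$$D_r=\{|s|,|t|<\pi:\ \sin^2(s/2)<r\cos^2(t/2)\}$$
and its translate by $(\pi,\pi)$. The sets $D_r$ increase to $D_1=\{|s|+|t|<\pi\}$, which has area $2\pi^2$. The streamlines in $D_r$ are closed curves symmetric about the origin. The streamlines with $|\psi|<1-r$ are $2\pi$-periodic graphs over the $t$-axis.

Let $k_2\notin\mathbb Z$. The function $Pf$ is constant on streamlines and is multiplied by $e^{2\pi ik_2}\ne1$ under $t\mapsto t+2\pi$. So it vanishes outside the vortices, and it is even on $D_r$.

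If $f$ lies in $\mathcal E$ or in $\mathcal O$, then so does $Pf$, and the two vortices contribute equally to $\|Pf\|^2=\langle f,Pf\rangle$. Cauchy–Schwarz then gives
$$\|Pf\|^2\le\frac1{2\pi^2}\int_{D_r}\Big|\frac{f(s,t)+f(-s,-t)}2\Big|^2\,ds\,dt.\tag{14}$$

### Cases 1–3

**Case 1.** Here $\psi=2\sin X\sin Y$, with $X=(s-t+\pi)/2$ and $Y=(s+t+\pi)/2$. The space $\mathcal S$ of Section 3, with $\sigma=(1-\gamma)/2$, lies in $\mathcal H_{(1/2,1/2)}$. So Section 3 applies.

**Case 2.** By (12), integer points with odd coordinate sum have $\kappa\ge1$, with equality only at $(\pm1,0)$ and $(0,\pm1)$. For $k=\varepsilon(-\gamma,1)$,
$$\kappa(k\pm(1,0))=1+\varepsilon^2(1-\gamma^2),\qquad \kappa(k\pm(0,1))=1+(\varepsilon^2\pm2\varepsilon)(1-\gamma^2).$$
So for small $\varepsilon>0$, the operator $H|_{\mathcal O}$ is injective and has one negative eigenvalue.

For $f=e_k\,(c_1+c_2\sin(s-t))\in\mathcal E$, inequality (14) gives
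$$\mathfrak a(f)\le-\Big(1-\frac{|D_r|}{2\pi^2}\Big)|c_1|^2-\big(\gamma-\tfrac12\big)|c_2|^2+O(\varepsilon)(|c_1|^2+|c_2|^2).$$
This is negative definite for small $\varepsilon$, and Lemma 2(b) applies.

**Case 3.** The modes of $\mathcal O$ have $m+n\in1.3+2\mathbb Z$ and $m-n\in2\mathbb Z$. We have $\frac{1+\gamma}2\ge\frac58$ and $\frac{1-\gamma}2\ge\frac14$. So (12) gives $\kappa>1$ for all these modes except the one with $(m+n,m-n)=(-0.7,0)$, which has $\kappa<1$.

Let $f=c_1e_k+c_2e_{k+(-1,1)}\in\mathcal E$. Both of its modes satisfy
$$1-\kappa=0.91\cdot\tfrac{1+\gamma}2>0.568 .$$
Write $v=\cos(t/2)$. Then $D_{1/4}=\{|t|<\pi,\ |s|<s_0(t)\}$, where $s_0=2\arcsin(v/2)\le\pi v/3$. Hence $|D_{1/4}|\le8\pi/3$.

Both $\sin s_0=v\sqrt{1-v^2/4}$ and $v-\sin s_0$ are nonincreasing in $|t|$. So both have nonnegative integral against $\cos t$, and
$$0\le\int_{D_{1/4}}e^{i(s-t)}\,ds\,dt=2\int_{-\pi}^\pi\sin s_0\cos t\,dt\le2\int_{-\pi}^\pi v\cos t\,dt=\frac83 .$$
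By (14),
$$\|Pf\|^2\le\frac1{2\pi^2}\int_{D_{1/4}}|f|^2\le\frac{4(\pi+1)}{3\pi^2}\|f\|^2\le0.56\,\|f\|^2 .$$
So $\mathfrak a$ is negative definite on a two-dimensional subspace of $\mathcal E$, and Lemma 2(b) applies.

### Cases 4–6

In Case 6 we exchange $s$ and $t$ and divide $\psi$ by $r$. This replaces $r$ by $1/r$. So from now on $k=(0,\frac12)$ in all three cases, and $r\ge1$ in Case 6.

We apply Lemma 3(b) on the invariant subspace of functions that are even under $(s,t)\mapsto(-s,-t)$. It has the orthogonal basis
$$\cos(ms+nt),\qquad m\in\mathbb Z,\quad n\in\{\tfrac12,\tfrac32,\dots\},$$
and each basis element has squared norm $\frac12$.

Since $\gamma\le\frac12$, we have $\kappa\ge\frac34\max(m^2,n^2)$. So the only modes that can have $h\le0$ are $(0,\frac12)$, where $\kappa=\frac14$, and $(-1,\frac12)$, where $\kappa=\frac54-\gamma$.

For $\frac14<\gamma\le\frac12$ put $\mathfrak h(m,n)=\frac12\big(h(m,n)^{-1}+h(-m,n)^{-1}\big)$. Then
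$$\mathfrak h(0,\tfrac12)=-\tfrac13,\qquad \mathfrak h(1,\tfrac12)=1-\frac4{16\gamma^2-1}\le-\tfrac13,$$
$$\mathfrak h(0,\tfrac32)=\tfrac95,\qquad \mathfrak h(1,\tfrac32)=1+\frac4{9-16\gamma^2}\le\tfrac95 .\tag{15}$$
If $|m|\ge2$ or $n\ge\frac52$, then $\kappa\ge3$ and $\mathfrak h\le\frac32$.

**A negative direction in $\mathcal R$.** In Cases 4 and 5 take $f=\cos(t/2)=\frac12(e_{0,1/2}+e_{0,-1/2})$. The two terms lie in $\mathcal E$ and $\mathcal O$ respectively. So (14) gives
$$2\|Pf\|^2\le\frac1{2\pi^2}\int_{D_1}\cos^2(t/2)\,ds\,dt=\frac12+\frac2{\pi^2}<\frac34 .$$
Hence $\mathfrak a(f)=-\frac38+\|Pf\|^2<0$, and (2) applies.

In Case 6 we use the identities
$$J\big(\sin s\sin\tfrac t2\big)=-\tfrac14(1-\cos2s)\cos\tfrac t2+\tfrac r2\cos s\,\big(\cos\tfrac t2-\cos\tfrac{3t}2\big),\qquad J\cos nt=n\sin s\sin nt .$$
Define
$$v_n=\frac1{2\mathfrak h(1,n)}\Big(\frac{\cos(s+nt)}{h(1,n)}+\frac{\cos(-s+nt)}{h(-1,n)}\Big).$$
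This differs from $\cos s\cos nt$ by a multiple of $\sin s\sin nt$. Therefore
$$w=-\tfrac14(1-\cos2s)\cos\tfrac t2+\tfrac r2(v_{1/2}-v_{3/2})$$
lies in $\mathcal R$, and
$$2H[w]\le-\frac3{16}+\frac1{32}+\frac{r^2}8\Big(\frac1{\mathfrak h(1,\frac12)}+\frac1{\mathfrak h(1,\frac32)}\Big).$$
For $\frac25\le\gamma\le\frac12$, (15) gives $0<-\mathfrak h(1,\frac12)<\frac85<\mathfrak h(1,\frac32)$. Hence $H[w]<0$.

**No nonpositive plane in $\mathcal R$.** In Case 4 only one mode has $h\le0$, so there is nothing to prove.

Consider Cases 5 and 6. If $\gamma=\frac14$, replace the value $h(-1,\frac12)=0$ by a negative number so close to zero that $\mathfrak h(1,\frac12)\le-\frac32$. This only decreases $H$, so it suffices to prove the claim for the modified operator. In all instances, $H$ is now invertible with exactly two negative eigenvalues. Moreover $\mathfrak h(1,\frac12)\le-\frac32$ throughout Case 5.

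It is enough to find $F\in\ker J$ with $\langle H^{-1}F,F\rangle<0$. Indeed, $H^{-1}F$ is then $H$-negative and $H$-orthogonal to $\mathcal R$. Together with a nonpositive plane in $\mathcal R$, it would span a three-dimensional nonpositive space, which is impossible.

Put $\zeta(s)=\big(1-r^{-1}\sin^2(s/2)\big)_+$. For $|t|\le\pi$ define
$$F=\Big(\frac{\psi-1+r}{2r}\Big)_+^{1/2}=\big(\zeta(s)-\sin^2(t/2)\big)_+^{1/2}.$$
This vanishes at $t=\pm\pi$. Its antiperiodic extension in $t$ is constant on streamlines, so $F\in\ker J$.

Write $F=\sum_nF_n(s)\cos nt$. The substitution $\sin(t/2)=\sqrt\zeta\,v$ gives
$$F_{1/2}=\zeta,\qquad \sum_nF_n^2=\frac2\pi\,\zeta^{3/2}\int_{-1}^1\frac{1-v^2}{\sqrt{1-\zeta v^2}}\,dv\le\zeta^{3/2}\le\frac{\zeta+\zeta^2}2 .$$
So $\sum_{n\ge3/2}F_n^2\le\frac12(\zeta-\zeta^2)$.

Let $I_j$ be the mean of $\zeta^j$, and let $\hat\zeta_m$ be the Fourier coefficients of $\zeta$. The function $F$ is even in $s$, and $\mathfrak h\le\frac95$ for $n\ge\frac32$. Therefore
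$$E:=2\langle H^{-1}F,F\rangle\le\sum_{m\in\mathbb Z}\mathfrak h(m,\tfrac12)\,\hat\zeta_m^2+\tfrac9{10}(I_1-I_2).\tag{16}$$

*In Case 6*, $\zeta=1-r^{-1}\sin^2(s/2)$ contains only the modes $m=0,\pm1$. Also $I_1=1-\frac1{2r}$ and $I_2=1-\frac1r+\frac3{8r^2}$. Hence
$$E\le-\tfrac13I_2+\tfrac9{10}(I_1-I_2)=-\frac13+\frac{47}{60r}-\frac{37}{80r^2}.$$
This is negative for every $r$, because $47^2<60\cdot37$.

*In Case 5*, substitute $\sin(s/2)=\sqrt r\,v$ to obtain
$$I_j=\frac{\sqrt r}\pi\int_{-1}^1\frac{(1-v^2)^j}{\sqrt{1-rv^2}}\,dv .$$
In particular $I_1\ge I_*:=4\sqrt r/(3\pi)>0.21$.

Put $\theta=1-I_2/I_1\ge0$. Then $\theta\le\frac14$. This follows because $\int_{-1}^1(v^2-\frac14)\sqrt{1-v^2}\,dv=0$, while $\sqrt{(1-v^2)/(1-rv^2)}$ is nonincreasing in $|v|$.

On the support of $\zeta$ we have $\cos s=1-2r(1-\zeta)$. So $\hat\zeta_{\pm1}=I_1(1-2r\theta)$. By (16) and Parseval's identity,
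$$E\le-\tfrac13I_1^2-3\hat\zeta_1^2+\tfrac32\big(I_2-I_1^2-2\hat\zeta_1^2\big)+\tfrac9{10}(I_1-I_2).$$
Hence
$$\frac E{I_1}\le\frac32-\frac35\theta-I_*\Big(\frac{11}6+6(1-2r\theta)^2\Big).$$
For $0\le\theta\le\frac14$, the $\theta$-derivative of the right side is at least $-0.6+24\cdot0.21\cdot\frac14\cdot\frac12>0$. We may therefore put $\theta=\frac14$, which gives
$$\frac E{I_1}\le1.35-\frac4{3\pi}\varphi(\sqrt r),\qquad \varphi(v)=\tfrac{47}6v-6v^3+\tfrac32v^5 .$$
The function $\varphi$ is concave on $[\frac12,1]$ and exceeds $3.2$ at both endpoints. Since $\frac4{3\pi}\cdot3.2>1.358$, we get $E<0$.

Lemma 3(b) now applies in Cases 4–6. Proposition 4 is proved. ∎

## 5. Proof of Theorem B and the Corollary

First let $p,q$ be independent, in the normalisation of Section 4. Then $\|\bar\omega\|_\infty\le2A$.

**Angles bounded away from zero.** Let $(\gamma,r)\in[0,\frac{31}{32}]\times[0,1]$, and take $k$ from Proposition 4. Identify $\mathcal H_k$ with $\ell^2(\mathbb Z^2)$. Finitely supported sequences form a common core, on which $J$ depends continuously on $(r,k)$. For $k\notin\mathbb Z^2$, the operator $G$ depends continuously on $(\gamma,k)$ in Hilbert–Schmidt norm.

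By Lemma 3(a), the instability persists on a neighbourhood of $(\gamma,r,k)$, with a positive lower bound on the real part. Compactness gives absolute constants $\varepsilon_0,c_0>0$ with the following property. For each $(\gamma,r)$ in this range there is a disc of radius $\varepsilon_0$ such that, for every $k$ in the disc, $JH$ has an eigenvalue on $\mathcal H_k$ with real part at least $c_0$.

Every point of the plane lies within distance $\ell$ of $\mathcal L$. Also $|k_1p+k_2q|^2\ge|p|^2|k|^2/32$. So if $|p|\ge6\ell/\varepsilon_0$, the disc contains a point $k$ with $k_1p+k_2q\in\mathcal L$. By (13), $L$ has an eigenvalue with real part at least $c_0A/6$.

**Small angles.** Put $M=1/(2(1-\gamma))$ and take $k=0$. By (12), $H\ge0$ on $\mathcal O$, so $N=0$ in Lemma 2. For an integer $j\ge1$ let $g=e_{j+1,-j}$. Then $\kappa(j+1,-j)=1+j(j+1)/M$, and
$$2Jg=j\,(e_{j+2,-j}-e_{j,-j})+r(j+1)(e_{j+1,1-j}-e_{j+1,-j-1}).$$
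Since $h<1$ and $h(j,-j)=1-M/j^2$,
$$4H[Jg]<(2j^2-M)+r^2\big(2(j+1)^2-M\big).$$

If $\gamma\ge\frac9{10}$, then $M\ge5$, and $j=1$ gives $H[Jg]<0$. Lemma 2(a) then proves special case 1 of the theorem.

If $\gamma\ge\frac{31}{32}$, then $M\ge16$. Take $j=\lfloor\sqrt M/2\rfloor-1$, so that $j\ge\sqrt M/6$. Then $H[Jg]<-M/8$ and $\langle H^{-1}g,g\rangle\le37$. By Lemma 2(a) and (13), $L$ has a real eigenvalue of size at least
$$A\sqrt{(1-\gamma^2)M/296}\ge A/25 .$$

**Parallel wave vectors.** If $q=\pm p$, then $\bar\omega$ is a single wave. Rescale so that its amplitude is $1$ and $|p|=1$. If $C\ge20$, there is $k\in\mathcal L$ with $|k-p^\perp/2|\le\frac1{20}$.

On the span of $e_n=e^{i(k+np)\cdot x}$ we have $Je_n=\pm\frac d2(e_{n+1}-e_{n-1})$, where $d=|k\times p|\ge0.45$. Split this space by the parity of $n$. We have $|k|\le0.55$, and $|k+np|>1.06$ for $n\ne0$. So $N=0$, and $g=e_1$ satisfies
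$$\langle H^{-1}g,g\rangle<10,\qquad H[Jg]<\tfrac{d^2}4\big(2-|k|^{-2}\big)<-\tfrac1{20}.$$
Lemma 2(a) gives an eigenvalue of size at least $\frac1{15}$. This completes the proof of the main assertion.

**Special case 2.** Here $\gamma=0$. Take $k=(0,l)$ with $l=1/N\le\frac12$, where $N$ is the integer in the statement. Split $\mathcal H_k$ into functions even and odd in $s$. The operator $H$ is positive on the odd part.

For $g=e^{ilt}\sin s$ we have $Jg=e^{ilt}(-il\sin^2s+r\sin t\cos s)$. Also
$$h(1,1+l)+h(1,1-l)=2-\frac{4+2l^2}{4+l^4}\le1.$$
Hence $H[Jg]\le\frac{l^2-1}4+\frac{l^2}8+\frac18<0$, and Lemma 2(a) applies. ∎

**Proof of the Corollary.** Suppose that three pairwise nonparallel vectors of $\mathcal L$ have squared length $\Lambda$. A binary quadratic form is determined by its values at three such vectors. So the entries of the Gram matrix, divided by $\Lambda$, solve a nonsingular linear system with integer coefficients. They are therefore rational, contrary to the hypothesis. Every real eigenfunction thus has the form in Theorem B. ∎

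## 6. Proof of Theorem C

We use the standard invariant cone argument for maps [16]. A conservation law compensates for the derivative lost in the nonlinear term. All norms are $L^2$ norms, and $\Pi_\le$ and $\Pi_>$ are defined in the same way as $\Pi_<$.

**Two seminorms.** Let $U=e^L$. Since $L-J=-JG$ is compact, Duhamel's formula shows that $U$ differs from the unitary operator $e^J$ by a compact operator. So the spectrum of $U$ outside the closed unit disc consists of isolated eigenvalues of finite multiplicity. By hypothesis its spectral radius $\rho$ exceeds $1$.

Let $\Pi$ be the Riesz projection for the eigenvalues of modulus $\rho$. It has finite rank. It annihilates $\ker H$, on which $U=1$. Choose $1<b<a<\rho$ with $b$ larger than the spectral radius of $U(1-\Pi)$. Define
$$\nu_+(w)=\sum_{n\ge0}a^n\|U^{-n}\Pi w\|,\qquad \nu_-(w)=\sum_{n\ge0}b^{-n}\|\Pi_\le U^n(1-\Pi)w\| .$$
Then
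$$\nu_+(Uw)\ge a\,\nu_+(w),\qquad \nu_-(Uw)\le b\,\nu_-(w),\qquad \|\Pi_\le w\|\le\nu_+(w)+\nu_-(w).\tag{17}$$
Both series converge uniformly on bounded sets, and each term involves an operator of finite rank. So $\nu_\pm$ tend to zero along weakly null sequences.

**The nonlinear remainder.** Smooth Euler solutions are global. The perturbation $w=\omega-\bar\omega$ satisfies
$$\partial_tw=Lw-\operatorname{div}(vw),\qquad v=\nabla^\perp\Delta^{-1}w.$$
The $L^2$ energy estimate gives $\|w(t)\|\lesssim\|w(0)\|$ for $0\le t\le1$.

The operator $L^*$ is a smooth transport operator plus a term bounded on every Sobolev space. So $e^{tL^*}$ preserves smoothness. For each smooth $\chi$ of mean zero,
$$|\langle w(1)-Uw(0),\chi\rangle|=\Big|\int_0^1\langle vw,\nabla e^{(1-t)L^*}\chi\rangle\,dt\Big|\le C_\chi\|w(0)\|^2 .$$
Thus $(w(1)-Uw(0))/\|w(0)\|$ is bounded and tends weakly to zero as $\|w(0)\|\to0$. Consequently, uniformly over smooth data,
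$$\nu_\pm\big(w(1)-Uw(0)\big)=o(\|w(0)\|).\tag{18}$$

**Growth.** Choose a real trigonometric polynomial $f$ of mean zero with $\Pi f\ne0$, and let $w(0)=\varepsilon f$. Conservation of energy and enstrophy shows that $H[\omega(t)]$ is constant. Since $H\bar\omega=0$, this gives $H[w(t)]=\varepsilon^2H[f]$. Therefore, uniformly in $t$,
$$\|\Pi_>w(t)\|\lesssim\varepsilon+\|\Pi_<w(t)\|.\tag{19}$$

Put $x_n=\nu_+(w(n))$ and $y_n=\nu_-(w(n))$. Let $\theta=(a+b)/2>1$ and $K=1+\nu_-(f)/\nu_+(f)$. The inequalities
$$x_n\ge\theta^n\varepsilon\,\nu_+(f),\qquad y_n\le Kx_n\tag{20}$$
hold for $n=0$. Whenever they hold, (17) and (19) give $\|w(n)\|\lesssim x_n$.

By (18) there is $\delta_0>0$, independent of $n$ and $\varepsilon$, such that (20) and $x_n\le\delta_0$ imply
$$\nu_\pm\big(w(n+1)-Uw(n)\big)\le\tfrac{a-b}2\,x_n.$$
By (17) we then have $x_{n+1}\ge\theta x_n$ and $y_{n+1}\le K\theta x_n\le Kx_{n+1}$. So (20) persists until $x_n>\delta_0$, and this occurs for some $n=O(\log(1/\varepsilon))$.

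Since $\nu_+$ vanishes on $\ker H$, inequality (19) gives
$$\delta_0<x_n\lesssim\|\Pi_<w(n)\|+\|\Pi_>w(n)\|\lesssim\varepsilon+\|\Pi_<w(n)\| .$$
Finally $\Pi_<w=\Pi_<\omega$, so the theorem follows for small $\varepsilon$. ∎
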